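# Representations of affine Hecke algebras with arbitrary parameters

Claude

*Autonomous unpublished manuscript*

This paper gives a classification and a construction of the irreducible modules of affine Hecke algebras in every rank, for all nonzero parameters, over an algebraically closed field of any characteristic. It extends [Ra], which treats rank two over $\mathbb C$ with a single parameter that is not a root of unity, and which expresses the hope for a combinatorial construction in all ranks. As in [Ra], the algebra is built on the weight lattice. In type $C$ we include the third parameter.

To each central character we attach a finite arrangement of affine hyperplanes, and we order its chambers by repeated nearest point projection. The results are as follows.

(a) Every irreducible module has a highest chamber, which determines it, and is obtained from the unique irreducible quotient of an explicit standard module (Theorem 2.5). There is no hypothesis on the parameters or on the field.

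(b) In characteristic zero, a recursion whose only input is the arrangement (with multiplicities) produces the highest chambers and all weight multiplicities of all irreducible modules (Theorem 3.1). This includes $F_4$ with unequal parameters and all roots of unity. It extends to arbitrary lattices (Corollary 3.3).

(c) If the stabilizer of the central character has order at most two, the answer has a closed form in every rank and characteristic (Theorem 4.1).

(d) In rank two the answer has a closed form for every central character, all parameters and every characteristic (Sections 5–7).

In positive characteristic we treat only the weight lattice. Outside (c) and (d), the highest chambers and the dimensions are then found by finite linear algebra, and we give no numerical formula. In type $A$ such a formula would give the dimensions of the irreducible modular representations of the symmetric groups.

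**Earlier work.** In rank two over $\mathbb C$, Davis [Da] treated equal parameters at roots of unity, Enomoto [En] treated $B_2$ with two parameters that are not roots of unity, and Antor [An] treated $G_2$ with two parameters generating a torsion free group. In higher rank there are the classifications of Kazhdan and Lusztig [KL], of Kato [Ka] in type $C$ under conditions on the parameters, and of Solleveld [So] for positive parameters. Lusztig [Lu2] and Lusztig and Yun [LY] gave combinatorial descriptions of canonical bases for graded Lie algebras, which govern the parameters coming from cuspidal local systems. The bilinear form in Section 3 is modelled on [LY]. The geometry used there for unequal parameters is due to Kato and Antor.

The algebra $\mathcal A$ of Section 2 is a relative of Webster's Steinberg algebras [We], and we follow the usual pattern for its basis theorem and its realization as an Ext algebra. Our order on chambers combines the optimal cocharacters of [He] with the alternation between the Langlands classification and its dual, used in [EM] and [Mk] to show that weights determine irreducible modules for real parameters. The highest words of [KR] are a model for (a). The regular case of (c) is Rodier's theorem [Ro]; see [Re] for nonregular principal series over $\mathbb C$.

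Section 1 describes the algebra at one central character. Sections 2 and 3 prove (a) and (b), Section 4 proves (c), and the remaining sections work out rank two.

## 1. Definitions and preliminary results

**The affine Hecke algebra.** Let $k$ be an algebraically closed field of characteristic $p\ge0$. Let $R$ be a reduced root system of rank $r$, viewed as a set of linear forms on a Euclidean space $E$. It has simple roots $\alpha_i$, dominant chamber $\Omega_0$, Weyl group $W$ and weight lattice $P$. Write $H_\alpha=\ker\alpha$. Let $k[X]$ be the group algebra of $P$, with basis $X^\lambda$.

Put $\bar\alpha=\alpha/2$ if $\alpha\in2P$, and $\bar\alpha=\alpha$ otherwise. The first case occurs only for the long roots of type $C_r$, $r\ge1$. Fix nonzero parameters, constant on $W$-orbits: $q_\alpha$ for $\alpha\notin2P$, and $a_\alpha,b_\alpha$ for $\alpha\in2P$. In the second case put $q_\alpha=-a_\alpha b_\alpha$. Define
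$$n_\alpha=\begin{cases}1-q_\alpha X^{-\alpha},&\alpha\notin2P,\\ (1-a_\alpha X^{-\bar\alpha})(1-b_\alpha X^{-\bar\alpha}),&\alpha\in2P,\end{cases}\qquad \partial_\alpha=\frac1{1-X^{-\alpha}}(1-s_\alpha).$$
The *affine Hecke algebra* $\tilde H$ is the algebra of operators on $k[X]$ generated by $k[X]$ and the $T_i=q_{\alpha_i}-n_{\alpha_i}\partial_{\alpha_i}$. The algebra of [Ra] is the case $q_\alpha=q^2$, $a_\alpha=-b_\alpha=q$, with rescaled generators.

We use the following standard facts.

* The $T_wX^\lambda$ form a basis of $\tilde H$, and $k[X]^W$ is central. Defining relations are the braid relations, $(T_i-q_{\alpha_i})(T_i+1)=0$, and
$$T_if=(s_if)T_i+q_{\alpha_i}(f-s_if)-n_{\alpha_i}\partial_{\alpha_i}(f),\qquad f\in k[X]\tag{1.1}$$
(see [Lu1], [Mac]). The $\partial_{\alpha_i}$ satisfy the braid relations and $\partial_{\alpha_i}^2=\partial_{\alpha_i}$.
* $k[X]$ is free of rank $|W|$ over $k[X]^W$, and $\mathrm{End}_{k[X]^W}(k[X])$ is generated by $k[X]$ and the $\partial_{\alpha_i}$ ([St2], [HLS]).
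* The stabilizer $W_t$ of a character $t:P\to k^*$ is the Weyl group of $R_t=\{\beta\in R\mid t(X^\beta)=1\}$ ([St1]).

**Central characters.** Irreducible modules are finite dimensional, and the weights of each lie in one orbit $Wt$, its *central character*. Fix $t$. The *principal series module* is $M(t)=\tilde H\otimes_{k[X]}k_t$. Let
$$\nu(\gamma)\in\{0,1,2\}$$
be the number of factors of $n_\gamma$ which vanish at $t$. The function $\nu$ on $R$ is $W_t$-invariant.

Let $S$ be the completion of $k[X]$ at $t$, with maximal ideal $\mathfrak m$. The completion of $k[X]^W$ at $Wt$ is $Z=S^{W_t}$, with maximal ideal $\mathfrak m_Z$. The irreducible modules with central character $t$ are the irreducible modules of $\hat H=\tilde H\otimes_{k[X]^W}Z$.

Let $D$ be the chamber of $W_t$ containing $\Omega_0$. It determines simple roots of $R_t$ and a length function $\ell$ on $W_t$. Each point of $Wt$ is $wt$ for exactly one $w$ with $\Omega=w^{-1}\Omega_0\subset D$. We thus label weights by the Weyl chambers $\Omega\subset D$. Weight spaces always mean generalized weight spaces.

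**Proposition 1.2.** *$\hat H$ is the algebra of operators on $\bigoplus_{\Omega\subset D}S$ generated by*

1. *multiplication by elements of $S$ on a single summand;*
2. *the* arrows *$\Omega\to\Omega'$, given by multiplication by $n_\gamma$, where $\Omega,\Omega'\subset D$ are adjacent along $H_\gamma$ and $\gamma>0$ on $\Omega'$;*
3. *the* loops *$n_\beta\partial_\beta$ at $\Omega$, where $\beta$ is a simple root of $R_t$ and $H_\beta$ is a wall of $\Omega$.*

*Proof.* By flatness, $\hat H$ acts faithfully on $k[X]\otimes Z$, which is the sum of the completions of $k[X]$ at the points $wt$. Identify the completion at $wt$ with $S$ by $w^{-1}$. Let $\Omega=w^{-1}\Omega_0$ and $\alpha=w^{-1}\alpha_i$.

If $\alpha\in R_t$, then $q_{\alpha_i}-T_i$ acts on the summand $\Omega$ as $n_\alpha\partial_\alpha$. Otherwise write $q_{\alpha_i}-T_i=c-cs_i$ with $c=n_{\alpha_i}/(1-X^{-\alpha_i})$. On the summand $\Omega$ the first term is an element of $S$. The second maps to the summand $s_\alpha\Omega$, by multiplication by $n_{-\alpha}$ times a unit. ∎

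**Nil-Hecke algebras.** For a standard parabolic subgroup $W'\subset W_t$, let $NH(W')$ be the algebra generated by $S$ and the $\partial_\beta$ with $s_\beta\in W'$ simple. It has the left $S$-basis $\partial_u$, $u\in W'$.

**Lemma 1.3.** *$S$ is free of rank $|W'|$ over $S^{W'}$, and $NH(W')=\mathrm{End}_{S^{W'}}(S)$. Hence $NH(W')$ has a unique irreducible module $U(W')$. It is the quotient of $S$ by the ideal generated by $\mathfrak m\cap S^{W'}$, and has dimension $|W'|$.*

*Proof.* The proof of Proposition 1.2 also applies when every $n_\alpha$ is replaced by $1$. The algebra is then $\mathrm{End}_{k[X]^W}(k[X])$, and restricting to one summand gives the case $W'=W_t$.

In general, $NH(W_t)\cong S^{\oplus|W_t|}$ is a free left $NH(W')$-module. So $S$ is a progenerator for $NH(W')$, and its endomorphism ring is the local ring $S^{W'}$. Morita's theorem gives the claim. ∎

For $\beta\in R_t$ we have
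$$\partial_\beta(X^\lambda)\equiv\langle\lambda,\beta^\vee\rangle\,t(X^\lambda)\pmod{\mathfrak m}.\tag{1.4}$$
It follows that $f\in\mathfrak m$ acts nontrivially on $U(\langle s_\beta\rangle)$ if and only if $\partial_\beta f\notin\mathfrak m$.

**The module $V(t)$.** Put $\bar S=S/\mathfrak m_ZS$. Then $V(t)=\bigoplus_{\Omega\subset D}\bar S$ is an $\tilde H$-module of dimension $|W|$.

**Proposition 1.5.** *$V(t)$ and $M(t)$ have the same composition factors, with multiplicities. Every irreducible module with central character $t$ is among them. If $\nu=0$ then $M(t)$ is irreducible.*

*Proof.* Let $F$ be the fraction field of $k[X]$. As a left $\tilde H$-module and right $F$-space,
$$\tilde H\otimes_{k[X]}F=F\rtimes W=\mathrm{End}_{F^W}(F)\cong F\otimes_{F^W}F.$$
So each $h\in\tilde H$ has the same characteristic polynomial on the free right $k[X]$-module $\tilde H$ as on the free $k[X]^W$-module $k[X]$. Specialize at $t$ and apply the Brauer–Nesbitt theorem.

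An irreducible module is a quotient of some $M(wt)$, and $V(wt)\cong V(t)$. The last claim follows from Proposition 1.2 and Lemma 1.3. ∎

## 2. Classification in arbitrary rank

**The arrangement.** Let $\mathcal H$ be the $W_t$-invariant arrangement in $E$ consisting of

* the *root hyperplanes* $H_\beta$, for $\beta\in R_t$;
* the *shifted hyperplanes* $\{\bar\gamma=1\}$, for $\gamma\in R$ with $\nu(\gamma)>0$.

Let $\mathcal C$ be the set of chambers of $\mathcal H$ contained in $D$.

Let $\mathcal A$ be the algebra of operators on $\bigoplus_{C\in\mathcal C}S$ generated by the following.

1. Multiplication by elements of $S$ on a single summand. Write $1_C$ for the projections.
2. For $C,C'\in\mathcal C$ adjacent along $\{\bar\gamma=1\}$, the *arrow* $C\to C'$. This is multiplication by $n_\gamma$ if $\bar\gamma>1$ on $C'$, and by $1$ otherwise.
3. The *loop* $\partial_\beta$ at $C$, when $\beta$ is a simple root of $R_t$ and $H_\beta$ is a wall of $C$.

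For an $\mathcal A$-module $M$ write $M_C=1_CM$.

A gallery in $E$ starting at $C\in\mathcal C$ can be folded into $D$ by $W_t$. Each crossing of a shifted hyperplane then gives an arrow, and each crossing of a root hyperplane gives a loop. Their product is the *operator* of the gallery. Every composable product of arrows and loops arises in this way.

For $C,C'\in\mathcal C$ and $u\in W_t$, choose a minimal gallery from $C$ to $uC'$, and let $\psi_u$ be its operator.

**Proposition 2.1.** *For any choice of these galleries, the $\psi_u$ form a basis of the left $S$-module $1_{C'}\mathcal A1_C$.*

*Proof.* In $\mathrm{Frac}(S)\rtimes W_t$, the operator $\psi_u$ is a nonzero multiple of $u^{-1}$ plus shorter terms. So the $\psi_u$ are independent.

To prove that they span, filter by the number of loops. Since $\partial_\beta f=(s_\beta f)\partial_\beta+\partial_\beta(f)$, coefficients can be moved to the left modulo lower terms. We claim that, modulo lower terms, the operator of a minimal gallery depends only on its ends.

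Two minimal galleries with the same ends are related by moves which exchange the two ways around a face of codimension two [Sa]. So consider one such face, which we may take in $\bar D$.

If no root hyperplane contains the face, the two operators are equal. If two root hyperplanes contain it, its affine span contains $0$, so no shifted hyperplane contains it. The two operators then agree by the braid relation.

Suppose exactly one root hyperplane $H_\beta$ contains the face. Let $C_1,\dots,C_m$ be the chambers of $\mathcal C$ around it, in order, and let $n(i,j)\in S$ be the product of the arrows from $C_j$ to $C_i$. The chamber opposite to $C_j$ is $s_\beta C_{j'}$, where $j'=m+1-j$. The two operators are
$$g=n(j',1)\,\partial_\beta\,n(1,j),\qquad g'=n(j',m)\,\partial_\beta\,n(m,j).$$
The two galleries cross the same hyperplanes in the same directions, so $g$ and $g'$ have the same coefficient of $s_\beta$. Hence $g-g'$ is multiplication by $g(1)-g'(1)$.

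By symmetry assume $j\le j'$. Then $n(j',j)$ divides both $n(j',1)$ and $n(m,j)$. It is $s_\beta$-invariant, because $s_\beta C_j$ and $s_\beta C_{j'}$ are opposite to $C_{j'}$ and $C_j$ respectively. Thus $g-g'\in S\,n(j',j)$, which is a lower term. This proves the claim.

Now take a gallery which is not minimal. Its longest minimal initial segment can be replaced by one that ends by crossing the hyperplane which is crossed next. This creates an immediate return. A return across a shifted hyperplane is multiplication by $n_\gamma$, and removing it shortens the gallery. A return across a root hyperplane gives $\partial_\beta^2=\partial_\beta$, a lower term. Induction on the number of loops, and then on the length, completes the proof. ∎

**Chambers at infinity.** For a Weyl chamber $\Omega$, let $C_\Omega$ be the chamber of $\mathcal H$ containing the points of $\Omega$ at which $|\bar\gamma|>1$ for all $\gamma\in R$. For an $\mathcal A$-module $M$ put
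$$M^\infty=\bigoplus_{\Omega\subset D}M_{C_\Omega}.$$

**Proposition 2.2.** *$\hat H=\bigoplus_{\Omega,\Omega'\subset D}1_{C_{\Omega'}}\mathcal A1_{C_\Omega}$. Hence $L\mapsto L^\infty$ is a bijection from the irreducible $\mathcal A$-modules with $L^\infty\neq0$ to the irreducible $\tilde H$-modules with central character $t$.*

*Proof.* Let $\Omega\subset D$ and $\Omega'$ be adjacent along $H_\gamma$, with $\gamma>0$ on $\Omega'$. A minimal gallery from $C_\Omega$ to $C_{\Omega'}$ crosses, in order, those of $\{\bar\gamma=-1\}$, $H_\gamma$, $\{\bar\gamma=1\}$ which lie in $\mathcal H$. Up to a unit, its operator is $n_\gamma$ if $\gamma\notin R_t$, and $n_\beta\partial_\beta$ if $\gamma=-\beta\in R_t$. These are the generators of Proposition 1.2, so $\hat H$ is contained in the right side.

Concatenating such galleries along a minimal gallery of Weyl chambers gives a minimal gallery of $\mathcal H$. So the basis in Proposition 2.1 can be chosen inside $\hat H$, and equality holds. The last assertion is the usual correspondence between the irreducible modules of an algebra and those of an idempotent truncation. ∎

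**The order on chambers.** Let $C$ be any chamber of $\mathcal H$. Put $K_0=\bar C$ and $\xi_0=0$, and define
$$x_j=\text{the point of }K_j\text{ nearest to }\xi_j,\qquad \xi_{j+1}=x_j-\xi_j,\qquad K_{j+1}=\mathbb R_{\ge0}(K_j-x_j).$$
Thus $K_{j+1}$ is the tangent cone of $K_j$ at $x_j$. Set
$$d(C)=(|\xi_1|,\dots,|\xi_r|),\qquad y_C=x_0+\varepsilon x_1+\dots+\varepsilon^rx_r,$$
where $\varepsilon>0$ is sufficiently small. We compare the sequences $d(C)$ lexicographically, and call $B$ *higher* than $C$ if $d(B)<d(C)$. The construction is $W_t$-equivariant.

Checking one linear inequality at a time gives the following observation.

$(*)$ A point $z_0+\varepsilon z_1+\varepsilon^2z_2+\cdots$ lies in a closed polyhedron $K$ for all small $\varepsilon>0$ if and only if $z_0\in K$, $z_1$ is in the tangent cone of $K$ at $z_0$, $z_2$ is in the tangent cone of that cone at $z_1$, and so on.

In particular $y_C\in\bar C$. Let $W_C$ be the stabilizer of $y_C$ in $W_t$.

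**Lemma 2.3.** *No shifted hyperplane contains $y_C$. Hence the chambers whose closure contains $y_C$ are the $uC$ with $u\in W_C$. If $C\in\mathcal C$, then $W_C$ is a standard parabolic subgroup, generated by reflections in walls of $C$.*

*Proof.* We first show that $\xi_{r+1}=0$. Let $j\ge1$. If $\xi_j=0$ then $x_j=\xi_{j+1}=0$. Suppose $\xi_j\neq0$.

By the nearest point property, $\xi_j$ pairs nonnegatively with the cone $K_j$. So $K_j\ne E$, and $\xi_j$ is orthogonal to the largest subspace contained in $K_j$. Since $K_j$ has interior points, $x_j\neq0$, and $\langle\xi_j,x_j\rangle=|x_j|^2>0$. Therefore $K_{j+1}=K_j+\mathbb Rx_j$ contains a strictly larger subspace. If $\xi_1,\dots,\xi_r$ are all nonzero, it follows that $K_{r+1}=E$, and so $\xi_{r+1}=0$.

If $\bar\gamma(y_C)=1$, then $\bar\gamma(x_0)=1$ and $\bar\gamma(x_j)=0$ for $j\ge1$. This gives $\bar\gamma(\xi_{r+1})=\pm1$, a contradiction. Near $y_C$ the arrangement is therefore the reflection arrangement of $W_C$. ∎

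**Lemma 2.4.** *Let $C,C'$ be chambers of $\mathcal H$ with $d(C)=d(C')$ and $y_C\neq y_{C'}$. Then some minimal gallery from $C$ to $C'$ passes through a higher chamber.*

*Proof.* Use primes for the data of $C'$. Let $j$ be the first index with $x_j\neq x_j'$. Then $\xi_i=\xi_i'$ for $i\le j$, and $x_j,x_j'$ are equally far from $\xi_j$. So their midpoint $z$ satisfies $|z-\xi_j|<|\xi_{j+1}|$.

Choose points of $C$ and $C'$, very close to $y_C$ and $y_{C'}$, whose midpoint lies in a chamber $B$. No hyperplane separates $B$ from both $C$ and $C'$, so $B$ lies on a minimal gallery from $C$ to $C'$. Moreover $\bar B$ contains
$$\tfrac12(y_C+y_{C'})=x_0+\dots+\varepsilon^{j-1}x_{j-1}+\varepsilon^jz+\cdots.$$
The face of $\mathcal H$ containing this point does not depend on the small number $\varepsilon$, so $(*)$ applies.

Suppose the sequence of nearest points for $B$ begins with $x_0,\dots,x_{l-1}$, where $l\le j$. By $(*)$, the set $K_l$ for $B$ contains $x_l$ if $l<j$, and contains $z$ if $l=j$. Nearest points are unique. So either $l<j$ and the next point for $B$ is $x_l$, or the next entry of $d(B)$ is smaller than $|\xi_{l+1}|$. Hence $d(B)<d(C)$. ∎

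**Irreducible representations.** For $C\in\mathcal C$, let $I_C$ be the two-sided ideal of $\mathcal A$ generated by the $1_B$ with $B$ higher than $C$. Call $C$ *good* if $1_C\notin I_C$. By Lemma 2.3, $NH(W_C)\subset1_C\mathcal A1_C$. Define the *standard module*
$$\Delta(C)=(\mathcal A/I_C)1_C\otimes_{NH(W_C)}U(W_C).$$
It is a module for $\mathcal A/\mathfrak m_Z\mathcal A$. This algebra has dimension $|\mathcal C|^2|W_t|^2$ and an explicit basis, so $\Delta(C)$ can be computed by finite linear algebra.

**Theorem 2.5.** *Let $k$, the parameters and $t$ be arbitrary.*

(a) *$\Delta(C)\neq0$ if and only if $C$ is good. In that case $\Delta(C)$ has a unique irreducible quotient $L(C)$, and*
$$\dim L(C)_C=|W_C|,\qquad L(C)_B=0\quad\text{if }B\ne C\text{ and }d(B)\le d(C).$$

(b) *The $L(C)$, for $C$ good, are the irreducible $\mathcal A$-modules, without repetition.*

(c) *The nonzero $L(C)^\infty$ are the irreducible $\tilde H$-modules with central character $t$, without repetition.*

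*Proof.* Let $C,C'\in\mathcal C$ have $d(C)=d(C')$, and let $u\in W_t$. Since $\bar D$ is a fundamental domain, $uy_{C'}=y_C$ forces $y_{C'}=y_C$. By Lemma 2.3 it then forces $C'=C$ and $u\in W_C$.

In all other cases Lemma 2.4 lets us choose $\psi_u\in I_C$. If $C'=C$ and $u\in W_C$, a minimal gallery from $C$ to $uC$ crosses only hyperplanes through $y_C$, so $\psi_u\in NH(W_C)$. Proposition 2.1 now gives
$$1_{C'}\mathcal A1_C\subset I_C\quad(C'\neq C),\qquad 1_C\mathcal A1_C=NH(W_C)+1_CI_C1_C.$$

Thus $1_C(\mathcal A/I_C)1_C$ is a quotient of $NH(W_C)$, and is nonzero exactly when $C$ is good. By Lemma 1.3, $\Delta(C)_C$ is $U(W_C)$ if $C$ is good, and is zero otherwise. It generates $\Delta(C)$. When $C$ is good, the sum of all submodules with zero $C$-component is therefore the unique maximal submodule. This proves (a), which also shows that the $L(C)$ are distinct.

Let $L$ be irreducible, and choose $C$ with $L_C\neq0$ and $d(C)$ minimal. Then $I_CL=0$, so $C$ is good. The space $L_C$ is irreducible over $1_C(\mathcal A/I_C)1_C$, hence is isomorphic to $U(W_C)$. So $L$ is a quotient of $\Delta(C)$. This proves (b), and (c) follows from Proposition 2.2. ∎

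## 3. Characters in characteristic zero

In this section $p=0$ and $R$ is irreducible. For reducible $R$ the algebra $\tilde H$ is a tensor product.

**The recursion.** For chambers $C,C'$ of $\mathcal H$, let $\sigma(C,C')$ be the sum of the $\nu(\gamma)$ over the shifted hyperplanes separating them. For $C\in\mathcal C$ put
$$[W_C]=\sum_{u\in W_C}v^{2\ell(u)-\ell(w_C)},$$
where $w_C$ is the longest element of $W_C$. On the $\mathbb Q(v)$-vector space with basis $m_C$, $C\in\mathcal C$, define a symmetric bilinear form by
$$(m_C,m_{C'})=\frac1{[W_C][W_{C'}]}\sum_{u\in W_t}v^{\sigma(C,uC')-2\ell(u)}.$$
Rational functions are expanded as Laurent series in $v$. A Laurent polynomial is *symmetric* if it is fixed by $v\mapsto v^{-1}$.

**Theorem 3.1.** *Take the chambers $C\in\mathcal C$ in order of increasing $d(C)$. There are unique symmetric $h_{BC}\in\mathbb Z[v,v^{-1}]$, indexed by the good chambers $B$ higher than $C$, such that*
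$$b_C=m_C-\sum_Bh_{BC}\,b_B$$
*satisfies $(b_C,b_B)\in v\mathbb Z[[v]]$ for all these $B$. The chamber $C$ is good if and only if $(b_C,b_C)\neq0$. Put $h_{BB}=1$, and $h_{BC}=0$ in the remaining cases. Then, for $B$ good and all $C\in\mathcal C$,*
$$\dim L(B)_C=|W_C|\,h_{BC}(1).$$

Taking $C=C_\Omega$ gives all weight multiplicities of all irreducible $\tilde H$-modules.

To compute $b_C$, start with $b=m_C$. Find a term $cv^{-j}$, $j\ge0$, of lowest degree among all the $(b,b_B)$. Subtract $c(v^j+v^{-j})b_B$ from $b$, or $cb_B$ if $j=0$, and repeat until no such term remains.

*Proof.* *Step 1: a grading.* The substitution $X^\lambda\mapsto t(X^\lambda)e^\lambda$ identifies $S$, $W_t$-equivariantly, with the completion of $S^{\rm gr}=\mathrm{Sym}(P\otimes k)$. Up to units, $n_\gamma$ becomes $\bar\gamma^{\nu(\gamma)}$ and $\partial_\beta$ becomes $\beta^{-1}(1-s_\beta)$. So $\mathcal A$ is the completion of the algebra $\mathcal A^{\rm gr}$ generated by $S^{\rm gr}$ and these arrows and loops.

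Give linear forms degree $2$, loops degree $-2$, and both arrows across $\{\bar\gamma=1\}$ degree $\nu(\gamma)$. The proof of Proposition 2.1 applies to $\mathcal A^{\rm gr}$, with $\partial_\beta^2=0$. It gives
$$\dim_v1_{C'}\mathcal A^{\rm gr}1_C=(1-v^2)^{-r}\sum_{u\in W_t}v^{\sigma(C,uC')-2\ell(u)}.\tag{3.2}$$
The algebra $\mathcal A^{\rm gr}$ is defined over $\mathbb Q$, so we may take $k=\bar{\mathbb Q}_l$ for a prime $l>3$.

*Step 2: a group and a representation.* Let $\mathbf G$ be the simply connected group with root system $R$ over an algebraically closed field $\mathbb F$. We choose $\mathbb F$ and a $\mathbf G$-module as follows.

* If $R$ is simply laced of rank at least $2$, take $\mathbb F=\mathbb C$ and the adjoint module, labelled by $q_\alpha$.
* In type $C_r$, take $\mathbb F=\mathbb C$ and $\Lambda^2\mathbb F^{2r}\oplus\mathbb F^{2r}\oplus\mathbb F^{2r}$, as in [Ka]. Label the summands by the parameter of the short roots, by $a$ and by $b$.
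* In types $B_r$ ($r\ge3$) and $F_4$ take $\mathbb F=\bar{\mathbb F}_2$, and in type $G_2$ take $\mathbb F=\bar{\mathbb F}_3$. The Lie algebra $\mathfrak g$ then has a submodule $\mathfrak g_s$ whose nonzero weights are the short roots [Hi]. As in [An], take $\mathfrak g_s\oplus\mathfrak g/\mathfrak g_s$, labelled by the parameters of the short and the long roots.

In each summand keep the weight spaces of those weights $\lambda$ for which $t(X^\lambda)$ equals the label. Call their sum $N$. Its nonzero weights are the $\bar\gamma$, with multiplicity $\nu(\gamma)$.

Let $G\subset\mathbf G$ be the connected reductive subgroup of maximal rank with root system $R_t$, and let $\mathbf B$ be its Borel subgroup corresponding to $D$. A root subgroup of $G$ shifts weights by multiples of a root $\beta$ with $t(X^\beta)=1$. So $N$ is $G$-stable.

For a chamber $C$, let $N_C\subset N$ be the sum of the weight spaces whose weights exceed $1$ on $C$. For $C\in\mathcal C$ this subspace is $\mathbf B$-stable. If $H_\beta$ is a wall of $C$, it is stable under the minimal parabolic subgroup $\mathbf P_\beta$. Let $Y_C=G\times_{\mathbf B}N_C$, and let $\mathcal F_C$ be the direct image of $\bar{\mathbb Q}_l[\dim Y_C]$ under the projective map $Y_C\to N$. Put
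$$\mathcal E=\bigoplus_{C,C'\in\mathcal C}\mathrm{Ext}^*_G(\mathcal F_C,\mathcal F_{C'}).$$

*Step 3: $\mathcal E\cong\mathcal A^{\rm gr}$.* The group $\mathrm{Ext}^j_G(\mathcal F_C,\mathcal F_{C'})$ is the equivariant Borel–Moore homology of $Y_C\times_NY_{C'}$ in degree $\dim Y_C+\dim Y_{C'}-j$; see [CG, §8.6].

Decompose this variety by the relative position $u\in W_t$ of the two flags. The piece for $u$ is a vector bundle, with fibre $N_C\cap N_{uC'}$, over a $G$-orbit of dimension $\dim G/\mathbf B+\ell(u)$. Its homology is even and is free of rank one over $S^{\rm gr}$. The generator has
$$j=\dim N_C+\dim N_{C'}-2\dim(N_C\cap N_{uC'})-2\ell(u)=\sigma(C,uC')-2\ell(u).$$
Hence $\mathcal E$ also has the graded dimensions (3.2).

The algebra $\mathcal E$ acts on $\bigoplus_CH^*_G(Y_C)=\bigoplus_CS^{\rm gr}$. Up to nonzero scalars, the generators of $\mathcal A^{\rm gr}$ are induced by elements of $\mathcal E$ of the same degrees:

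* Chern classes give $S^{\rm gr}$.
* Restriction and pushforward along an inclusion $Y_C\subset Y_{C'}$ give the two arrows. The Euler class is $\bar\gamma^{\nu(\gamma)}$.
* Pushforward followed by pullback along the $\mathbb P^1$-bundle $Y_C\to G\times_{\mathbf P_\beta}N_C$ gives the loop.

So the image of $\mathcal E$ contains $\mathcal A^{\rm gr}$. The graded dimensions agree, and therefore $\mathcal E\cong\mathcal A^{\rm gr}$.

*Step 4: the recursion.* By the decomposition theorem ([BBD], [BL]), $\mathcal F_C$ is a direct sum of shifts of simple equivariant perverse sheaves. By the relative hard Lefschetz theorem, the graded multiplicities are symmetric. Between simple perverse sheaves there is no Ext in negative degree, and only scalars in degree zero.

It follows that the multiplicity spaces are exactly the irreducible modules of the completion $\mathcal A$ of $\mathcal E$. By Theorem 2.5, the simple sheaves which occur can be labelled $\mathcal P_B$, for $B$ good, so that $L(B)_C$ is the multiplicity space of $\mathcal P_B$ in $\mathcal F_C$.

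This space is a graded module for the nil-Hecke algebra of $W_C$. Its graded dimension is therefore $[W_C]h'_{BC}$ for a symmetric $h'_{BC}\in\mathbb Z[v,v^{-1}]$. Theorem 2.5(a) gives $h'_{BB}=1$, and $h'_{BC}=0$ unless $B=C$ or $B$ is higher than $C$.

Give the $\mathbb Q(v)$-space with basis $\mathcal P_B$ the form
$$(\mathcal P_B,\mathcal P_{B'})=(1-v^2)^r\dim_v\mathrm{Ext}^*_G(\mathcal P_B,\mathcal P_{B'})\in\delta_{BB'}+v\mathbb Z[[v]].$$
By Step 3, the map $m_C\mapsto\sum_Bh'_{BC}\mathcal P_B$ preserves the forms.

Assume inductively that $b_B\mapsto\mathcal P_B$ for the good chambers $B$ higher than $C$. With $h=h'$, the element $b_C$ maps to $\mathcal P_C$ if $C$ is good, and to $0$ otherwise. So this choice satisfies the required condition, and $(b_C,b_C)\neq0$ exactly when $C$ is good.

Finally, suppose two solutions differ by $\sum_Bg_Bb_B$, with the $g_B$ symmetric and not all zero. The lowest power of $v$ occurring in the $g_B$ is some $v^{-j}$ with $j\ge0$. If it occurs in $g_{B_0}$, it also occurs in $(\sum_Bg_Bb_B,b_{B_0})$. This is impossible, so the solution is unique. ∎

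**An example.** In type $A_2$ let $t(X^{\alpha_1})=1$ and $t(X^{\alpha_2})=q\neq\pm1$. In order of increasing $d$, the chambers in $D$ are
$$C_0=\{\alpha_1+\alpha_2<1\},\qquad C_1=\{\alpha_2<1<\alpha_1+\alpha_2\},\qquad C_2=\{1<\alpha_2\},$$
with $|W_C|=2,1,2$. With $\kappa=(1+v^2)^{-1}$, the matrix of the form is
$$\begin{pmatrix}\kappa&1&v^2\kappa\\1&2&1\\v^2\kappa&1&\kappa\end{pmatrix}.$$
We get $b_0=m_0$, $b_1=m_1-b_0$ and $b_2=m_2-b_1$, with $(b_2,b_2)=0$. There are two irreducible modules, with weight multiplicities $(2,1,0)$ and $(0,1,2)$.

**Other lattices.** Replace $P$ by the character lattice $\Lambda$ of any root datum with irreducible root system. After doubling the roots whose coroots are divisible by $2$, the definitions of Section 1 give the general affine Hecke algebra of [Lu1]. The stabilizer of $t$ is now $W(R_t)\rtimes\Gamma$, where $\Gamma$ preserves $D$.

Define $\mathcal A$ using $W(R_t)$. Since $p=0$, Lemma 1.3 is the usual structure theorem for the nil-Hecke algebra of a polynomial ring. So Theorems 2.5(a),(b) and 3.1 hold for $\mathcal A$ with the same proofs. Here $\mathbf G$ has character lattice $\Lambda$, and in type $C$ one uses the characteristic $2$ module if the long roots are not in $2\Lambda$. The group $\Gamma$ acts on $\mathcal A$ and on $\mathcal C$, preserving $d$.

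**Corollary 3.3.** *The irreducible modules with central character $t$ are indexed by the $\Gamma$-orbits of pairs $(C,\rho)$, where $C$ is good, $L(C)^\infty\neq0$, and $\rho$ is an irreducible representation of the stabilizer $\Gamma_C$. The weight space at $\Omega$ has dimension*
$$\dim\rho\sum_{g\in\Gamma/\Gamma_C}\dim L(gC)_{C_\Omega}.$$

*Proof.* In Proposition 1.2 the chambers $\Omega$ and $g\Omega$, for $g\in\Gamma$, now label the same weight. Keeping all these summands gives an algebra Morita equivalent to $\hat H$. It has additional generators $g:\Omega\to g\Omega$, which come from the identity map of the common weight space. So it is the semidirect product of $\Gamma$ with the algebra in Proposition 2.2.

Twisting by $g$ sends $L(C)$ to $L(gC)$. The group $\Gamma_C$ acts on $U(W_C)$, hence on $\Delta(C)$ and $L(C)$, compatibly with its action on $\mathcal A$. So no cocycle appears. By Clifford theory [RR], the irreducible modules are those induced from the $L(C)^\infty\otimes\rho$. ∎

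## 4. Central characters with small stabilizer

We return to the weight lattice and to arbitrary $p$. In the rest of the paper we decompose $V(t)$ directly, using Propositions 1.2 and 1.5. Units of $S$ may be dropped from the generators.

For $\gamma\notin R_t$ put $\mu(\gamma)=\nu(\gamma)+\nu(-\gamma)$, and call $H_\gamma$ *singular* if $\mu(\gamma)>0$. The singular hyperplanes cut $D$ into *regions*. A region *carries* a module if the weights of the module are exactly the Weyl chambers in that region.

**Stabilizers of order at most two.** When $W_t=\{1,s_\beta\}$ we use three more terms.

* A *boundary region* is one containing a Weyl chamber with wall $H_\beta$.
* A singular hyperplane $H_\gamma$ is *active* if $\mu(\gamma)=1$ and $\langle\bar\gamma,\beta^\vee\rangle\neq0$ in $k$.
* Two regions are *linked* if exactly one singular hyperplane separates them and it is active.

**Theorem 4.1.** *Let the rank, the parameters and $k$ be arbitrary. The following are complete lists of the irreducible modules with central character $t$.*

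(a) *If $W_t=1$, each region carries one module. It has one dimensional weight spaces and occurs once in $M(t)$.*

(b) *Let $W_t=\{1,s_\beta\}$ and $\nu(\beta)=0$. Each boundary region gives one module, occurring once in $M(t)$. Its weight multiplicities are $2$ on that region, $1$ on the regions linked to it, and $0$ elsewhere. Any other region is linked to $c\le2$ boundary regions. If $c\le1$ it carries one module, which has one dimensional weight spaces and occurs $2-c$ times.*

(c) *Let $W_t=\{1,s_\beta\}$ and $\nu(\beta)>0$. All weight spaces of irreducible modules have dimension at most one. If $q_\beta\neq-1$, a boundary region carries two modules, each occurring once. In every other case a region carries one module, occurring twice.*

*Proof.* In (b) and (c) we have $\bar S=k[x]/(x^2)$. A submodule of $V(t)$ meets each summand in $0$, $kx$ or $\bar S$. Form a directed graph with vertices $\Omega^+$ and $\Omega^-$, standing for $1$ and $x$ in the summand $\Omega$, and with the following edges.

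* $\Omega^+\to\Omega^-$ for every $\Omega$.
* For a step $\Omega\to\Omega'$ across $H_\gamma$, with $\gamma>0$ on $\Omega'$: the edges $\Omega^\pm\to\Omega'^\pm$ if $\nu(\gamma)=0$, and the edge $\Omega^+\to\Omega'^-$ if $\nu(\gamma)=1$ and $\langle\bar\gamma,\beta^\vee\rangle\neq0$ in $k$.
* The *upward edge* $\Omega^-\to\Omega^+$, if $H_\beta$ is a wall of $\Omega$ and $\nu(\beta)=0$.

By (1.4), submodules correspond to sets of vertices closed under the edges. So composition factors correspond to strongly connected components.

Let $\Sigma(\Omega)$ be the set of $\gamma\notin R_t$ which are positive on $\Omega$ and have $\nu(\gamma)>0$. This set determines the region of $\Omega$, and conversely. It can gain an element only along an edge $\Omega^+\to\Omega'^-$. It then gains a single root $\gamma$, and $s_\beta\gamma\ne\gamma$. Hence a closed path with no upward edge stays at one level in one region. The same argument with a single level proves (a).

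Now cut a closed path at its upward edges. Each piece runs from some $\Omega_1^+$ to some $\Omega_2^-$ and gains at most one root. Both chambers have the wall $H_\beta$, so $\Sigma(\Omega_1)$ and $\Sigma(\Omega_2)$ are $s_\beta$-stable. Therefore $\Sigma(\Omega_2)\subset\Sigma(\Omega_1)$. Going around the path, all these sets are equal, so all the upward edges lie in one boundary region.

A piece which leaves that region must gain and lose one and the same root $\gamma$, with no other change. So it crosses an active hyperplane $H_\gamma$ and returns. Its level in the linked region is $+$ if $\gamma\in\Sigma(\Omega_1)$, and $-$ otherwise. Conversely, every linked region can be visited in this way. Thus in (b) the component of a boundary region consists of both levels over it and one level over each linked region.

Every remaining component, in (b) or (c), is one level over one region. On it $S$ acts through $k$, and the arrows act by the scalars $n_\gamma(t)$. So the two levels over a region without loops give isomorphic modules.

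In (c), the loop $\theta=n_\beta\partial_\beta$ is a nonzero endomorphism of the rank two $Z$-module $S$. It kills $1$ and satisfies $\theta^2=(1+q_\beta)\theta$, so its trace is $1+q_\beta$. It therefore acts by $0$ on the level $+$ and by $1+q_\beta$ on the level $-$. ∎

**Two commuting reflections.** Let $R$ have type $C_2$ or $G_2$, and let $R_t=\{\pm\beta,\pm\beta'\}$. Then $p\neq2$, and $t(X^\gamma)=-1$ for all other roots $\gamma$.

In a list of numbers, each entry will stand for one isomorphism class, and an exponent gives its multiplicity. Let $\mathcal L_\beta$ be the list $(2)$, $(1,1)$ or $(1^2)$ according as $\nu(\beta)=0$, $1$ or $2$.

**Proposition 4.2.** *In this situation the composition factors of $M(t)$ are as follows. The numbers are the dimensions of the nonzero weight spaces.*

(a) *If there is one region, they are given by the products of an entry of $\mathcal L_\beta$ and an entry of $\mathcal L_{\beta'}$. Multiplicities also multiply.*

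(b) *Suppose there are two regions, separated by $H_\gamma$, that $\nu(\beta)=\nu(\beta')=0$, and that $\langle\gamma,\beta^\vee\rangle\langle\gamma,\beta'^\vee\rangle\neq0$ in $k$. Then there is one irreducible module. All its weight spaces have dimension $2$, and it occurs twice.*

(c) *Otherwise each irreducible module is carried by a region. The region next to $H_\beta$ carries $\mathcal L_\beta$ with multiplicities doubled, and likewise for $\beta'$. A middle region carries $(1^4)$.*

*Proof.* Put $x=X^\beta-X^{-\beta}$ and $y=X^{\beta'}-X^{-\beta'}$. Then $S=k[[x,y]]$, the two reflections change the signs of the variables, and $\bar S=k[x,y]/(x^2,y^2)$.

Up to units, the loops are $x^{\nu(\beta)}\,\partial/\partial x$ and $y^{\nu(\beta')}\,\partial/\partial y$ on the basis $1,x,y,xy$. Both arrows across a singular $H_\gamma$ are multiplication by a nonzero linear form $\xi x+\eta y$, up to units. By (1.4), $\xi\ne0$ exactly when $\langle\gamma,\beta^\vee\rangle\neq0$ in $k$, and similarly for $\eta$. Arrows inside a region are units. In case (a), $V(t)$ thus reduces to a tensor product of two rank one modules.

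Suppose there are at least two regions. Give $x^iy^j$ the degree $i+j$, with two exceptions. In the region next to $H_\beta$ give it the degree $j+\frac12$ if $\nu(\beta)=0$. In the region next to $H_{\beta'}$ give it the degree $i+\frac12$ if $\nu(\beta')=0$. No generator lowers the degree, so we obtain a filtration by submodules.

A singular arrow strictly raises the degree unless it joins two exceptional regions. If there is no such arrow, the layers split by regions, and give the factors in (c).

In the remaining case there are two layers, each of dimension two at every chamber. In each layer the singular arrow sends the vector of lower total degree at its source to a multiple of the vector of higher total degree at its target. The two multiples are $\xi$ and $\eta$, and they are interchanged between the layers. If $\xi\eta\neq0$, the layers are irreducible, and rescaling one region shows that they are isomorphic. If $\xi\eta=0$, each layer has one factor on each region. ∎

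**Central characters fixed by $W$.** Let $W_t=W$. Two reductions will be used.

(4.3) If $\nu(\alpha_i)>0$ for all $i$, then (1.1) shows that the maximal ideal of $t$ generates the same left and right ideal of $\tilde H$. So $M(t)$ is the regular representation of the finite Hecke algebra.

(4.4) Suppose that in type $C_2$ or $G_2$ we have $n_\alpha=1-X^{-\alpha}$ for the roots of one length. The corresponding generator $T_i$ is a reflection $s$. Then $\tilde H=\tilde H'\rtimes\langle s\rangle$, where $\tilde H'$ is the affine Hecke algebra of the roots of the other length, on the same lattice. The module $M(t)$ is induced from the principal series of $\tilde H'$. An irreducible $\tilde H'$-module not fixed by $s$ induces to an irreducible module. One fixed by $s$ gives two factors, which are isomorphic exactly when $p=2$.

## 5. Classification for $A_1$, $A_1\times A_1$ and $A_2$

Type $A_1$ is contained in Theorem 4.1. The irreducible modules for $A_1\times A_1$ are the tensor products of two modules for $A_1$.

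In all the tables, an entry lists the dimensions of the composition factors of $M(t)$, one for each isomorphism class, with multiplicities as exponents. We omit the central characters in Theorem 4.1(a),(c). For these, each dimension is the number of Weyl chambers in a region.

**Irreducible representations.** In type $A_2$ let $t(X^{\alpha_1})=1$ and $t(X^{\alpha_2})=z$.

| Central character | Parameter | Composition factors |
|---|---|---|
| $z\neq1$ | $q\neq1,\ z\neq q^{\pm1}$ | $6$ |
| | $z=q^{\pm1}\neq-1$ | $3,3$ |
| | $z=q=-1$ | $2,2,1^2$ |
| $z=1$ | $q\neq1$ | $6$ |
| | $q=1$ | $1,1,2^2$; for $p=2$: $1^2,2^2$; for $p=3$: $1^3,1^3$ |

**Table 5.1.** Type $A_2$.

**The analysis.** For $z\neq1$, the two hyperplanes meeting $D$ both have value $z$, and Theorem 4.1(b) applies. For $z=1$, use Proposition 1.5 and (4.3).

For type $G_2$ we also need the subalgebra $\tilde H_Q$ built on the root lattice $Q$ of $A_2$.

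**Lemma 5.2.** *Let $q\neq1$. If $p\neq3$, then $M(1)$ is irreducible over $\tilde H_Q$. If $p=3$, it is the sum of three nonisomorphic two dimensional irreducible modules, and the diagram automorphism fixes exactly one of them.*

*Proof.* The algebra $\tilde H$ is graded by $P/Q$, with $\tilde H_Q$ in degree zero. The orbit sums $e_1,e_2$ of the fundamental weights are central, have nonzero degree, and act on $M(1)$ by $3$. If $p\neq3$, then $\tilde H$ and $\tilde H_Q$ therefore have the same image.

Let $p=3$. We have $\tilde H=\tilde H_Q\rtimes\mathbb Z/3$, where $\mathbb Z/3$ rotates the Iwahori–Matsumoto generators $T_0,T_1,T_2$. Since $q^2+q+1\neq0$, the finite Hecke algebra has a two dimensional irreducible module. Extend it to $\tilde H_Q$ by $T_0=T_1$.

Its three rotations are distinguished by which two generators agree. So they induce to an irreducible $\tilde H$-module of dimension $6$. On it $e_1$ and $e_2$ are scalars which permute the three summands cyclically, so they vanish. The central character is therefore $1$, and the module is $M(1)$. The diagram automorphism exchanges $T_1$ and $T_2$ and fixes $T_0$, so it fixes only the summand with $T_1=T_2$. ∎

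## 6. Classification for $C_2$

The short roots $\pm\varepsilon_1\pm\varepsilon_2$ have parameter $q$, and the long roots $\pm2\varepsilon_i$ have parameters $a,b$. Put $X_i=X^{\varepsilon_i}$ and write $t=(t(X_1),t(X_2))$. Let $e(z)$ be the number of terms of the pair $(a,b)$ equal to $z$.

**Irreducible representations.** If $|W_t|=2$, three hyperplanes meet $D$. The outer two have the same value $\mu_1$ of $\mu$. Up to conjugacy there are two families, both with $z^2\neq1$.

* $t=(z,z)$. Here $\nu(\beta)=0$ means $q\neq1$. We have $\mu_1=e(z)+e(z^{-1})$, and the middle hyperplane is singular when $z^2=q^{\pm1}$.
* $t=(z,y)$ with $y=\pm1$. Here $\nu(\beta)=0$ means $e(y)=0$. We have $\mu_1=1$ if $zy=q^{\pm1}$, and $\mu_1=0$ otherwise. The middle hyperplane is singular when $e(z)+e(z^{-1})>0$.

| $\mu_1$ | Middle not singular | Middle singular |
|---|---|---|
| $0$ | $8$ | $4,4$ |
| $1$ | $4,4$ | $3,3,1,1$ |
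| $2$ | $2,2,2^2$ | $2,2,1^2,1^2$ |

**Table 6.1.** Stabilizer of order two, $\nu(\beta)=0$.

The central characters with a larger stabilizer are $(1,-1)$, for $p\neq2$, and $(y,y)$ with $y=\pm1$.

| $\{e(1),e(-1)\}$ | $q\neq-1$ | $q=-1$ |
|---|---|---|
| $\{0,0\}$ | $8$ | $4^2$ |
| $\{1,0\}$ | $4,4$ | $1^2,1^2,2^2$ |
| $\{2,0\}$ | $4^2$ | $1^4,2^2$ |
| $\{1,1\}$ | $2,2,2,2$ | $1^2,1^2,1^2,1^2$ |

**Table 6.2.** The central character $(1,-1)$.

| $e(y)$ | $q\neq1$ | $q=1$, $p\ne2$ | $q=1$, $p=2$ |
|---|---|---|---|
| $0$ | $8$ | $4,4$ | $4^2$ |
| $1$ | $4,4$ | $1,1,1,1,2^2$ | $1^2,1^2,2^2$ |
| $2$ | $2^2,2^2$ | $1^4,1^4$ | $1^8$ |

**Table 6.3.** The central characters $(y,y)$.

**The analysis.** Table 6.1 is Theorem 4.1(b). The outer hyperplanes have $\langle\bar\gamma,\beta^\vee\rangle=\pm1$, and the middle one has $\langle\bar\gamma,\beta^\vee\rangle=0$. Table 6.2 is Proposition 4.2.

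*Central character $(y,y)$.* After changing the signs of $X_1,X_2,a,b$ if necessary, assume $y=1$. The row $e(1)=0$ follows from Proposition 1.5 and (4.4).

If $q=1$ and $e(1)>0$, use (4.3). The finite Hecke algebra is the wreath product of $k[T]/((T+ab)(T+1))$ with $S_2$, and $ab=1$ exactly when $e(1)=2$.

Now let $q\neq1$ and $a=1$. Let $T_1$ and $T_2$ correspond to $\varepsilon_1-\varepsilon_2$ and $2\varepsilon_2$. The module $M(t)$ is filtered by two four dimensional modules $I_+,I_-$. They are induced from the characters of $\langle k[X],T_2\rangle$ with weight $t$ and with $T_2=-b$ and $T_2=-1$ respectively.

By Lemma 1.3, every composition factor has even dimension, and a two dimensional one restricts to $U(\langle s_1\rangle)$. On this space $X_1=1+J$ and $X_2=1-J$, with $J\neq0=J^2$, and $T_1$ does not preserve the image of $J$.

The operator $\theta=-b-T_2$ commutes with $X_1$, so $\theta=c+c'J$. Relation (1.1) for $f=X_2$ reads $2c=1-b$. The quadratic relation gives $c\in\{0,1-b\}$. Together these force $b=1$.

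So if $b\neq1$, the modules $I_\pm$ are irreducible. They are not isomorphic, since the eigenvalue $-b$ of $T_2$ has multiplicity $3$ in $I_+$ and $1$ in $I_-$.

If $b=1$, then $I_+=I_-$. On $U(\langle s_1\rangle)$ the operator $T_2=-1-c'J$ satisfies all the relations except possibly the braid relation. That relation holds if $c'=0$. It also holds if $\mathrm{tr}(T_1T_2)=0$, since $(T_1T_2)^2$ and $(T_2T_1)^2$ are then the same scalar.

We have $\mathrm{tr}\,T_1=q-1\neq0$ and $\mathrm{tr}(T_1J)\neq0$, so the second condition determines a nonzero $c'$. This gives two nonisomorphic irreducible modules of dimension two. Both are quotients of $I_+$, so they are its composition factors.

## 7. Classification for $G_2$

Let $q_s$ and $q_l$ be the parameters of the short and the long roots.

**Irreducible representations.** If $W_t=\{1,s_\beta\}$, five hyperplanes meet $D$, and $s_\beta$ pairs the first with the fifth and the second with the fourth. Let $z$ be the value of $t$ on a root defining the first. The lengths and values of the first three roots are as follows.

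* $\beta$ short, $z^2\neq1$: long with value $z$, short with value $z$, long with value $z^2$.
* $\beta$ long, $z^2\neq1\neq z^3$: short with value $z$, long with value $z^3$, short with value $z^2$.

A hyperplane is singular when its value is $q_\gamma^{\pm1}$. A singular first hyperplane is active unless $\beta$ is short and $p=3$. A singular second hyperplane is active unless $\beta$ is long and $z^3=q_l=-1$.

| First | Second | Third not singular | Third singular |
|---|---|---|---|
| not singular | not singular | $12$ | $6,6$ |
| not singular | active | $6,6$ | $5,5,1,1$ |
| not singular | singular, not active | $4,4,2^2$ | $4,4,1^2,1^2$ |
| active | not singular | $6,6$ | $4,4,2,2$ |
| active | singular | $3,3,1,1,2^2$ | $3,3,1,1,1^2,1^2$ |
| singular, not active | not singular | $2,2,4^2$ | does not occur |
| singular, not active | singular | $2,2,1^2,1^2,2^2$ | does not occur |

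**Table 7.1.** Stabilizer of order two, $q_\beta\neq1$.

There are at most three central characters with a larger stabilizer. They are $t=1$, a point $t_2$ of order two with $R_t$ of type $A_1\times A_1$ (for $p\neq2$), and a point $t_3$ of order three with $R_t$ the set of long roots (for $p\neq3$). Put $\Phi=q_s^2+q_s+1$.

| $t$ | Parameters | Composition factors | Exceptions |
|---|---|---|---|
| $t_2$ | $q_s,q_l\neq\pm1$ | $12$ | |
| | one is $1$, the other not $\pm1$ | $6,6$ | |
| | $q_s=q_l=1$ | $3,3,3,3$ | |
| | $q_s=-1,\ q_l\neq\pm1$ | $6^2$ | |
| | $q_l=-1,\ q_s\neq\pm1$ | $6^2$ | $p=3$: $2^2,4^2$ |
| | $\{q_s,q_l\}=\{1,-1\}$ | $1^2,1^2,4^2$ | |
| | $q_s=q_l=-1$ | $2^2,2^2,1^4$ | |
| $t_3$ | $q_l\neq1,\ \Phi\neq0$ | $12$ | |
| | $q_l\neq1,\ \Phi=0$ | $6,6$ | |
| | $q_l=1,\ \Phi\neq0$ | $2,2,4^2$ | $p=2$: $2^2,4^2$ |
| | $q_l=1,\ \Phi=0$ | $1^3,1^3,1^3,1^3$ | $p=2$: $1^6,1^6$ |
| $1$ | $q_s,q_l\neq1$ | $12$ | |
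| | $q_s=1\neq q_l$ | $6,6$ | $p=2$: $6^2$ |
| | $q_l=1\neq q_s$ | $6,6$ | $p=2$: $6^2$; $p=3$: $2,2,4^2$ |
| | $q_s=q_l=1$ | $1,1,1,1,2^2,2^2$ | $p=2$: $1^4,2^4$; $p=3$: $1^3,1^3,1^3,1^3$ |

**Table 7.2.** Stabilizer of rank two.

**The analysis.** Table 7.1 is Theorem 4.1(b). The characteristic enters because a long root pairs to $0$ or $\pm3$ with a short coroot. If $\beta$ is short and the first and third hyperplanes are both singular, then $z^3=1\neq z$, so $p\neq3$. The entries $12$ in Table 7.2 follow from Proposition 1.5.

*Central character $t_2$.* Starting from the short wall of $D$, one meets a long hyperplane, a short hyperplane, and then the long wall. An interior hyperplane is singular when its parameter is $-1$. A wall has $\nu=1$ when its parameter is $1$, and $\nu=0$ otherwise. Apply Proposition 4.2.

*Central character $t_3$.* There are two Weyl chambers in $D$, each with one long wall. They are separated by a short hyperplane $H_\gamma$, which has $\mu(\gamma)=1$ if $\Phi=0$, and $\mu(\gamma)=0$ otherwise.

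Let $q_l\neq1$ and $\Phi=0$. Then $M(t)$ is filtered by the two modules induced from one dimensional modules of the parabolic subalgebra of the short simple root. Counting coset representatives, as in [Ra, Lemma 1.17], gives the weight multiplicities $(4,2)$ and $(2,4)$.

By Lemma 1.3 and (1.4), every nonzero weight space of a module has even dimension, and $n_\gamma n_{-\gamma}$ acts nontrivially on it. This element is the product of the two arrows. So every composition factor has both weights, each with multiplicity at least $2$. The two induced modules are therefore irreducible, and they are distinct.

Let $q_l=1$ and $\Phi\neq0$. Up to units, the generators in Proposition 1.2 are those of $k[X]\rtimes W$. So the factors are induced from the composition factors of the regular representation of $W_t=S_3$.

Let $q_l=1$ and $\Phi=0$. The loops are the operators $1-s_\beta$. One arrow is a unit and the other lies in $\mathfrak m$. Order the two chambers so that the first arrow goes from the first to the second. Then
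$$(\mathfrak m^j\bar S,\ \mathfrak m^j\bar S)\supset(\mathfrak m^{j+1}\bar S,\ \mathfrak m^j\bar S)\supset(\mathfrak m^{j+1}\bar S,\ \mathfrak m^{j+1}\bar S)$$
are submodules. Each layer lives on one chamber, where $S$ acts through $k$ and $s_\beta$ acts as an involution. So all the factors are one dimensional, and are determined by the chamber and the eigenvalue of $s_\beta$. For $p\neq2$, each eigenvalue occurs three times on $\bar S$.

*Central character $1$.* If $q_s=q_l=1$, use (4.3) and $W\cong S_3\times\mathbb Z/2$. If exactly one parameter is $1$, use (4.4). The lattice of $G_2$ is the weight lattice of the long $A_2$ and the root lattice of the short $A_2$. So the principal series of $\tilde H'$ is given by Proposition 1.5 when $q_s=1$, and by Lemma 5.2 when $q_l=1$.
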